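# Semisimple real Gromov–Witten theory: classification, reconstruction and Virasoro constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the real analogue of the Givental–Teleman theorem. The real extensions of a semisimple cohomological field theory are classified by one vector-valued power series, through an explicit graph sum. Consequently, for a real-oriented symplectic manifold of odd complex dimension whose quantum cohomology is semisimple along the anti-invariant locus, the real Gromov–Witten invariants of all genera are determined by genus 0. We also formulate and prove real Virasoro constraints for these manifolds.

## 1. Introduction

Real Gromov–Witten invariants count holomorphic curves preserved by an anti-symplectic involution. Georgieva and Zinger [GZ1] found a WDVV-type relation for the genus 0 invariants with conjugate pairs of constraints, and used it to compute them for odd-dimensional projective spaces. They later constructed these invariants in all genera for real-oriented manifolds of odd complex dimension [GZ2].

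In the complex theory, the passage from genus 0 to all genera is the theorem of Givental [Gi] and Teleman [T]. No real counterpart has been known. The strongest positive-genus results I know concern special targets:

- torus localization formulas for projective spaces [GZ3], with low-degree computations in [NZ];
- the local theory of curves, due to Georgieva and Ionel [GI];
- Guidoni's signed real Hurwitz theory [Gu], and his integrable hierarchies for $\mathbb P^1$ (see [GZ5, §1]).

Georgieva and Zinger established real Kontsevich–Manin axioms in [GZ5] as "a base for establishing analogues of Givental's and Teleman's results". They note there that a real analogue of the Virasoro conjecture is unknown even for target curves.

This paper proves the following.

- **Theorem A** classifies all real extensions of a semisimple cohomological field theory (CohFT).
- **Theorem B** reconstructs real Gromov–Witten theory in all genera from genus 0.
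- **Theorem C** gives the real Virasoro constraints.
- **Corollary D** solves the problem of [GZ1] in every genus.
- **Corollary E** gives a topological criterion for the existence of real rational curves.

No torus action is needed. For example, the results apply to odd-dimensional projective spaces blown up at any number of conjugate pairs of points. As in [GZ1, GZ5], all constraints come in conjugate pairs; real point constraints are not treated.

In odd dimension the involution reverses the Poincaré pairing, so it fixes no idempotent of the canonical basis. Givental's formula colours each component of a curve by such an idempotent, and an invariant component cannot be coloured equivariantly. This suggests that the real theory is carried by curves with no invariant component, and we prove that it is.

I use Teleman's method of raising the genus and cancelling Euler classes of boundary strata. That method fails at real nodes, whose Euler classes vanish. The new ingredient is Proposition 4.1, a homological stability theorem for real curves in which real nodes are allowed. The proof of Theorem C adapts Givental's conjugation argument.

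## 2. Definitions and results

Coefficients lie in a field $\mathbb K$ isomorphic to $\mathbb C$.

### 2.1. Real curves

A *real curve* is a stable curve $C$ with an antiholomorphic involution $c$ and $\ell\ge1$ marked pairs $z_i^+\ne z_i^-=c(z_i^+)$, such that $C/c$ is connected. Either $C$ is connected, or it is a *doublet* $P\sqcup\bar P$. Its genus is $g=1-\chi(\mathcal O_C)$.

Real curves form a compact orbifold $\overline{\mathcal N}_{g,\ell}$ without boundary, of dimension $3g-3+2\ell$ and usually non-orientable. Let $\overline{\mathcal R}_{g,\ell}$ be the part parametrizing connected curves.

Non-real nodes come in conjugate pairs, and each pair has one complex smoothing parameter. A real node has one real smoothing parameter. It is an *E-node* if $c$ exchanges its branches, and an *H-node* otherwise.

Given marked pairs $x^\pm,y^\pm$ on one real curve or on two, a *gluing map* $\xi$ identifies $x^+$ with $y^+$ and $x^-$ with $y^-$. Its normal bundle is the complex line $T_{x^+}\otimes T_{y^+}$, so it has a Gysin map $\xi^!$ on homology.

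### 2.2. Real extensions

Let $\Omega$ be a CohFT with unit $\mathbf 1$ on a vector space $V$ with pairing $\eta$ (see [PPZ]). We regard its values as homology classes on $\overline{\mathcal M}_{h,\ell}$. Inserting $\sum a_kz^k$ at a marked point means inserting $\sum a_k\psi^k$.

A *conjugation* of $\Omega$ is a linear involution $\iota$ of $V$ with $\iota\mathbf 1=\mathbf 1$ and
$$\mathrm{conj}_*\,\Omega_{h,\ell}(a_1,\dots,a_\ell)=\Omega_{h,\ell}(\sigma a_1,\dots,\sigma a_\ell),\qquad(\sigma a)(z):=-\iota\,a(-z).\tag{1}$$
Here $\mathrm{conj}$ is complex conjugation of $\overline{\mathcal M}_{h,\ell}$. It negates the $\psi$-classes, so (1) for $a_i\in V$ implies (1) for $a_i\in V[[z]]$. Write $V_\pm$ for the $\pm1$-eigenspaces of $\iota$.

**Definition.** A *real extension* of $(\Omega,\iota)$ is a family of linear maps $\Theta_{g,\ell}:V^{\otimes\ell}\to H_{\rm even}(\overline{\mathcal N}_{g,\ell})$ with the following properties.

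- **(R1)** $\Theta$ is $S_\ell$-equivariant, and exchanging $z_i^+$ with $z_i^-$ replaces $a_i$ by $\sigma a_i$.
- **(R2)** For every gluing map, $\xi^!\Theta$ equals $\Theta$, or $\Theta\times\Theta$, with $\eta^{-1}$ inserted at $(x^+,y^+)$.
- **(R3)** $\Theta=\Omega$ on doublets $P\sqcup\bar P$ with all $z_i^+\in P$.

Nothing is assumed at real nodes.

### 2.3. The classification

Assume that $\Omega$ is semisimple, with idempotent basis $e_i$ and $\theta_i=\eta(e_i,e_i)\neq0$. By (1) for $(h,\ell)=(0,3)$, the map $\iota$ is an algebra automorphism and $\eta(\iota a,\iota b)=-\eta(a,b)$. Hence **$\iota$ permutes the $e_i$ without fixed points.**

Let $\Omega^0$ be the codimension 0 part of $\Omega$. Teleman's theorem ([T], in the notation of [PPZ]) gives a unique $R\in1+z\,\mathrm{End}(V)[[z]]$ with $R(z)R^*(-z)=1$ and the following property. Put
$$T=z(1-R^{-1})\mathbf 1,\qquad \mathsf V(z,w)=\frac{\eta^{-1}-\big(R^{-1}(z)\otimes R^{-1}(w)\big)\eta^{-1}}{z+w},$$
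$$\Lambda_{h,\ell}(a)=\sum_{j\ge0}\frac1{j!}\,\pi_*\Omega^0_{h,\ell+j}(a,T,\dots,T),$$
where $\pi$ forgets the last $j$ points. Then $\Omega$ is the sum over stable graphs with $\Lambda$ at the vertices, $\mathsf V$ on the edges and $R^{-1}a_i$ on the legs.

The classes $\Lambda$ satisfy the gluing axioms. They vanish when two different $e_i$ are inserted.

Applying $\mathrm{conj}_*$ to this graph sum and using (1) shows that $\sigma R\sigma$ has the same property as $R$. By uniqueness, $R$ commutes with $\sigma$. Therefore $\sigma T=T$, $(\sigma\otimes\sigma)\mathsf V=\mathsf V$, and $\Lambda$ satisfies (1).

An *imaginary graph* $\Gamma$ is the dual graph, with its involution, of a real curve having no invariant irreducible component. Choose one vertex $v$ from each conjugate pair. Gluing complex curves $P_v$ and their conjugates gives a map
$$\xi_\Gamma:\prod_v\overline{\mathcal M}_{h_v,n_v}\to\overline{\mathcal N}_{g,\ell}.$$
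By convention, inserting $a$ at $\bar x\in\bar P_v$ means inserting $\sigma a$ at $x\in P_v$.

For a $\sigma$-invariant series $D\in V[[z]]^\sigma$, define
$$\Theta^D_{g,\ell}(a_1,\dots,a_\ell)=\sum_\Gamma\frac1{|\mathrm{Aut}\,\Gamma|}\,\xi_{\Gamma*}\prod_v\Lambda_{h_v,n_v},\tag{2}$$
with these insertions:

- $R^{-1}a_i$ at $z_i^+$;
- $\mathsf V$ at the two branches of one node from each conjugate pair;
- $R^{-1}D$ at one branch of each E-node.

By the symmetries just noted, none of the choices matters.

**Theorem A.** *Let $\Omega$ be a semisimple CohFT with unit and conjugation. Then $D\mapsto\Theta^D$ is a bijection from $V[[z]]^\sigma$ to the set of real extensions. Moreover, for $\ell\ge2$ and $a_i\in V_-$,*
$$\int\Theta^D_{0,\ell}(a_1,\dots,a_\ell)=2^{\ell-1}\int\Omega_{0,\ell+1}(a_1,\dots,a_\ell,D),\tag{3}$$
*and these genus 0 numbers determine $D$.*

### 2.4. Real Gromov–Witten theory

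Let $(X,\omega,\phi)$ be a compact connected real symplectic $2n$-manifold with $n$ odd. Fix a real orientation in the sense of [GI, GZ4]. Part of this datum is a line bundle $L$ with $\det TX\cong L\otimes\phi^*\bar L$.

We use the foundations of [GZ2, GZ4, GZ5]. The moduli spaces of real maps carry even-dimensional virtual classes, compatible with forgetting marked pairs and with splitting at a conjugate pair of nodes. We use the orientations of [GZ4, §3] built from the projection orientation. They satisfy:

- **(O1)** Exchanging the points of a marked pair reverses the orientation.
- **(O2)** Splitting at a conjugate pair of nodes introduces no sign.
- **(O3)** On a disjoint union, the orientation is $(-1)^{\frac{n-1}2(g_1-1)(g_2-1)}$ times the product orientation.
- **(O4)** On doublets with all $z_i^+$ on a half of class $B$, it is $\varepsilon(B)=(-1)^{\langle c_1(L),\phi_*B\rangle}$ times the complex orientation.

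Curve classes are taken modulo torsion. Weight complex maps of class $B$ by $\varepsilon(B)q^{B-\phi_*B}$. Weight real maps of class $B$ and genus $g$ by $q^B$ if $g$ is odd, and by $\mathrm i^{(n-1)/2}q^B$ if $g$ is even. **These weights are understood from now on.**

Let $\iota=\phi^*$, and let $\tau=\sum\tau^\alpha\gamma_\alpha$ be a formal general element of the $(-1)$-eigenspace, with $\gamma_\alpha\in H^{2p_\alpha}(X)$. Let $\mathbb K$ be the algebraic closure of the fraction field of $\mathrm{Nov}[[\tau]]$, where $\mathrm{Nov}$ is the complex Novikov ring. Put $V=H^*(X;\mathbb K)$, and let $\Omega$ be the complex Gromov–Witten CohFT shifted by $\tau$.

We call $X$ *real semisimple* if $H^{\rm odd}(X;\mathbb Q)=0$ and the quantum product $*$ of $\Omega$ is semisimple. Examples are given in §7.

Let $I_{g,\ell}(a)\in H_*(\overline{\mathcal N}_{g,\ell})$ be the weighted real Gromov–Witten classes, including doublets. Set
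$$\Theta_{g,\ell}(a)=\sum_{j\ge0}\frac1{2^jj!}\,\pi_*I_{g,\ell+j}(a,\tau,\dots,\tau).\tag{4}$$
Let $E=c_1(X)+\sum(1-p_\alpha)\tau^\alpha\gamma_\alpha$, and let $\mu$ act on $H^{2p}$ by $p-n/2$. By [T, §8], $R$ is determined by genus 0 through
$$[R_{k+1},E*]=(k+\mu)R_k.\tag{5}$$

**Theorem B.** *If $X$ is real semisimple, then $\Theta=\Theta^D$, where $D=\sum D_kz^k\in V[[z]]^\sigma$ is determined by*
$$2\eta(a*b,D_0)=\int\Theta_{0,2}(a,b)\quad(a,b\in V_-),\qquad E*D_{k+1}=-\big(k+\tfrac12+\mu\big)D_k.\tag{6}$$
*All real descendant invariants of $X$, in all genera, are determined by its real and complex primary invariants of genus 0.*

For $\mathbf t\in V[z]^\sigma$, define the descendant potentials of connected curves and the total real potential by
$$F^{\mathbb C}_h=\sum_\ell\frac{\langle\mathbf t,\dots,\mathbf t\rangle_{h,\ell}}{\ell!},\qquad F^{\mathbb R}_g=\sum_\ell\frac{\langle\mathbf t,\dots,\mathbf t\rangle^\phi_{g,\ell}}{2^\ell\,\ell!},$$
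$$Z=\exp\Big(\tfrac12\sum_h\epsilon^{2h-2}F_h^{\mathbb C}+\sum_g\epsilon^{g-1}F^{\mathbb R}_g\Big).$$
By (O1), restricting to $\sigma$-invariant $\mathbf t$ loses no real invariant.

Choose coordinates on $V[z]$ dual to a basis $\gamma z^k$ of $\sigma$-eigenvectors. Let $L_m$ be the usual Virasoro operators of $X$, with genus parameter $\hbar$. For even $m\ge0$, obtain $L_m^\phi$ from $L_m$ as follows: delete every term involving an anti-invariant coordinate or its derivative, put $\hbar=2\epsilon^2$, and halve the constant term of $L_0$.

**Theorem C.** *If $X$ is real semisimple, then $L_m^\phi Z=0$ for every even $m\ge0$.*

If the quantum product is already semisimple at $\tau=0$, the proofs also give $\Theta=\Theta^D$ and (6) at $\tau=0$.

**Corollary D.** *Let $X=\mathbb P^{2N-1}$ with either of its two standard involutions, and let $\tau=0$. Thus $V=\mathbb K[H]/(H^{2N}-(-1)^Nq^2)$. Let $s=\pm1$ be the unweighted signed count of real lines through a conjugate pair of points. The real Gromov–Witten classes of all genera are given by (2), with $R$ from (5) and*
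$$D(z)=\frac{\mathrm i^{N-1}s\,q}2\sum_{k\ge0}(-z)^kH^{-k-1}\prod_{j=0}^{k-1}\Big(\Big\lfloor\frac j{2N}\Big\rfloor+\frac12\Big).$$

**Corollary E.** *If $X$ is real semisimple, then*
$$\eta(E,D_0*D_0)=\tfrac12\operatorname{tr}(\phi^*\mu).\tag{7}$$
*In particular, if $\operatorname{tr}(\phi^*\mu)\ne0$, some real genus 0 invariant of nonzero degree does not vanish.*

Identity (7) is a cancellation between annulus and Klein bottle terms, in the spirit of Walcher's tadpole cancellation [Wal].

## 3. The graph sum is a real extension

Property (R1) is built into (2). On doublets, (2) is Teleman's formula, which gives (R3).

For (R2), the disjoint union of the sources of all gluing maps parametrizes real curves with a chosen branch $x^+$ of a non-real node. Its fibre product with $\xi_\Gamma$ has two kinds of components.

1. The node is an edge of $\Gamma$. The excess bundle is $T_{x^+}\otimes T_{y^+}$, so the insertion at $(x^+,y^+)$ is $-(z+w)\mathsf V$.
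2. The node is internal to a vertex of $\Gamma$. The intersection is transverse, and the gluing axiom for $\Lambda$ inserts $\eta^{-1}$.

Cutting the node identifies the groupoid of terms of the first kind with that of all imaginary graphs of the cut curve. It identifies the terms of the second kind with those graphs in which $x^+$ and $y^+$ do not lie on conjugate vertices.

The missing graphs may be added to the second sum. In such a graph, $\eta^{-1}=\sum\theta_i^{-1}e_i\otimes e_i$ puts both $e_i$ and $\iota e_i\neq e_i$ at one vertex, so the contribution is zero. The total insertion is therefore
$$\eta^{-1}-(z+w)\mathsf V=(R^{-1}\otimes R^{-1})\eta^{-1}.$$
This is (R2).

An imaginary graph of genus 0 consists of two conjugate trees joined at one E-node. The marked points can be distributed between them in $2^{\ell-1}$ ways, and these contribute equally when $a_i\in V_-$. This proves (3). The next lemma then shows that (3) determines $D$.

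**Lemma 3.1.** *Let $v\in V[[z]]^\sigma$. If $\int\Omega_{0,\ell+1}(a_1,\dots,a_\ell,v)=0$ for all $\ell\ge2$ and all $a_i\in V_-$, then $v=0$.*

*Proof.* Write $v=v_jz^j+\cdots$, so that $\iota v_j=(-1)^{j+1}v_j$. Taking $\ell=j+2$ gives $\eta(a_1\cdots a_{j+2},v_j)=0$. The space $V_-$ contains an element $\sum\pm e_i$ of square $\mathbf 1$. Hence these products span the $(-1)^j$-eigenspace of $\iota$. That space pairs perfectly with the opposite eigenspace, so $v_j=0$. ∎

It remains to prove that every real extension is some $\Theta^D$.

## 4. Homological stability with real nodes

In §§4–5, cohomology of an orbifold $\mathcal Y$ has coefficients in its orientation system. For closed $\mathcal Z\subset\mathcal Y$, we then have
$$H^j(\mathcal Y,\mathcal Y\setminus\mathcal Z)=H^{BM}_{\dim\mathcal Y-j}(\mathcal Z),$$
where $H^{BM}$ is Borel–Moore homology. A *framing* of a marked point is a nonzero tangent vector there.

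For a connected real curve $C$, let $P$ be the irreducible component containing $z_1^+$. The *remainder* is the union of the components other than $P$ and $cP$. Let $\rho(C)$ be the degree of $\omega_C^{\log}$ on the remainder. Under a small deformation, $\rho$ drops if a node joining $P\cup cP$ to the remainder is smoothed, and is otherwise unchanged.

For $\ell\geq2$, define two orbifolds.

- $\mathcal W=\mathcal W_{g,\ell}(K)$ consists of the curves in $\overline{\mathcal R}_{g,\ell}$ with $\rho\le K$ and $z_2^+\in P\cup cP$, together with framings at $z_1^+$ and $z_2^+$.
- $\mathcal U=\mathcal U_{g,\ell}$ is the open subset where $\rho=0$ and all nodes are real.

Let $\mathcal X$ be either space. The locus $P\ne cP$ is the disjoint union of two closed sets: $\mathcal X^+$, where $z_2^+\in P$, and $\mathcal X^-$, where $z_2^+\in cP$.

Define $\mathcal X'$ like $\mathcal X$, but without the second marked pair. For large $g$, the forgetful map $p:\mathcal X\to\mathcal X'$ is a submersion with oriented fibres.

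**Proposition 4.1.** *Fix $\ell$, $K$ and $d$. For all large $g$, the map*
$$p^*:H^j(\mathcal X')\to H^j(\mathcal X\setminus\mathcal X^-)$$
*is an isomorphism for $j\le d$. The same holds with $\mathcal X^+$ in place of $\mathcal X^-$.*

We use the stability theorems of Harer [Har] and Wahl [Wah, Theorem A] in the following form. Consider mapping class groups, fixing the boundary pointwise, of compact surfaces with at least two boundary circles. Capping one circle induces an isomorphism on integral homology in a range that tends to infinity with the genus. This holds for both orientable and non-orientable surfaces.

The same is true for rational coefficients twisted by a sign character of the capped group. Indeed, the relative homology with sign-twisted integer coefficients is finitely generated. The twist disappears modulo 2, so this homology is finite in the stable range.

We also need an arc complex. Let $\Sigma$ be a compact connected orientable surface of genus $\gamma$, and let $U\subset\Sigma$ be finite and nonempty. Let $r$ be the number of interior points of $U$ plus the number of boundary circles meeting $U$. Put $b=2\gamma+r-1$.

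Let $\mathsf A$ be the complex of isotopy classes of systems of essential arcs with ends in $U$ and disjoint interiors. Let $\mathsf B\subset\mathsf A$ consist of the systems with connected complement.

**Lemma 4.2.** *$\mathsf B$ is $(b-2)$-connected.*

For $U\subset\partial\Sigma$ this goes back to [Har]. We include the standard argument to cover interior points.

*Proof.* Induct on $\dim\mathsf A$. The case $b=0$ is vacuous. If $b\ge1$, then $\mathsf B$ is nonempty, and $\mathsf A$ is contractible by Hatcher's theorem [Hat], whose exceptional cases have $b=0$.

Extend a simplicial map $S^k\to\mathsf B$, with $k\le b-2$, to a simplicial map $f$ from a triangulated $(k+1)$-ball to $\mathsf A$. Call a simplex $s$ *bad* if every arc of $f(s)$ has different components of $\Sigma\setminus f(s)$ on its two sides. A simplex maps into $\mathsf B$ exactly when it has no bad face.

Take a bad simplex $s$ of maximal dimension $j$. Its $a\le j+1$ arcs cut $\Sigma$ into $u\ge2$ pieces. Euler characteristics give
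$$\textstyle\sum b_i=b-a+u-1\ge b-j.$$
By maximality, the link $S^{k-j}$ of $s$ maps to the join of the complexes $\mathsf B$ of the pieces. By induction this join is $(b-j-2)$-connected, so the map on the link extends over a ball.

Replace the star of $s$ by the join of $\partial s$ with that ball. This removes $s$ and creates no new bad simplex. Repeating the process moves $f$ into $\mathsf B$. ∎

Finally, suppose $\mathcal M=\mathcal T/G$, where $\mathcal T$ is a contractible manifold with corners and the discrete group $G$ acts properly. Lefschetz duality identifies $H^{BM}_{\dim\mathcal M-j}(\mathcal M)$ with the twisted equivariant group $H^j_G(\mathcal T,\partial\mathcal T)$. Hence
$$\partial\mathcal T\text{ is }(b-2)\text{-connected}\quad\Longrightarrow\quad H^{BM}_{\dim\mathcal M-j}(\mathcal M)=0\ \text{ for }j<b.\tag{8}$$

*Proof of Proposition 4.1.* Exchanging $z_2^\pm$ interchanges the two assertions, so we prove the first.

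Delete the nodes and real points of $C$, and let $Q$ be the component containing $z_1^+$. The set $\mathcal B=\{z_2^+\notin Q\}\subset\mathcal X$ is closed and contains $\mathcal X^-$. On $\mathcal B\setminus\mathcal X^-$, the component $P$ is invariant, and the real locus of its normalization separates $z_1^+$ from $z_2^+$.

**Step 1: $p:\mathcal X\setminus\mathcal B\to\mathcal X'$ is a cohomology isomorphism in degrees $\le d$.**

Let $\nu$ count the nodes on $P\cup cP$ other than E-nodes. Let $k$ count the E-nodes on $P$ together with the real circles of $P$ that contain no node. Smoothing an E-node produces such a circle for one sign of the parameter, and no real point for the other sign. So $(\rho,\nu,k)$ is upper semicontinuous in the lexicographic order, and its level sets are orbifolds with corners.

The map $p^*$ respects the Borel–Moore spectral sequences of this filtration. It therefore suffices to consider a component $\mathcal S\subset\mathcal X'$ of a level set, of codimension at most $d+2$. We show that $p^*$ is an isomorphism on its Borel–Moore homology in the top $d+3$ degrees.

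Cutting at the $\nu$ nodes presents finite covers of $\mathcal S$ and its preimage as $\mathcal M\times Y$ and $\mathcal M_1\times Y$. Here $Y$ parametrizes the remainder. The spaces $\mathcal M$ and $\mathcal M_1$ parametrize the cut curve $P\cup cP$, without and with the second pair. Let $\Sigma$ be the quotient of the cut curve by $c$.

*Suppose $k\ge1$.* The $k$ circles and E-nodes are boundary components of $\Sigma$ with hyperbolic lengths in $[0,\infty)$. In Fenchel–Nielsen coordinates, the Teichmüller spaces of both $\mathcal M$ and $\mathcal M_1$ have the form $\mathbb R^a\times[0,\infty)^k$. Their boundaries are contractible. By (8), both Borel–Moore homologies vanish.

*Suppose $k=0$.* Every real circle then contains a branch of a node, and $\nu\le d+2$. So the numbers of boundary circles and special points of $\Sigma$ are bounded. Since $\rho\le K$, the genus of $\Sigma$ tends to infinity with $g$.

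Orient the real circles, which is a further finite cover, and frame all non-real special points. Then $\mathcal M_1\to\mathcal M$ becomes the map of classifying spaces induced by capping the boundary circle at $z_2$. Indeed, its fibre is the space of framed unmarked points of $Q$. Up to homotopy, this is the oriented frame bundle of the punctured surface $\Sigma$ if $\Sigma$ is orientable, and its full frame bundle otherwise.

The boundary circle at $z_1$ remains, so sign-twisted Harer–Wahl stability applies. Gysin sequences remove the extra framings, and transfer removes the finite covers.

**Step 2: $H^j(\mathcal X\setminus\mathcal X^-,\mathcal X\setminus\mathcal B)=0$ for $j\le d+1$.**

This group is $H^{BM}_{\dim\mathcal X-j}(\mathcal B\setminus\mathcal X^-)$. Filter $\mathcal B\setminus\mathcal X^-$ by $(\rho,\nu')$, where $\nu'$ counts the nodes on $P$ other than H-nodes joining $P$ to itself. Level sets with $\nu'>d+1$ have too small a dimension to contribute.

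Each component of a remaining level set is finitely covered by a product $\mathcal M\times Y$. Now $\mathcal M$ parametrizes irreducible curves with an involution and marked points, having only H-nodes, whose normalization is divided by its real locus. Their arithmetic genus $b$ tends to infinity with $g$.

At an H-node, choose real coordinates $x,y$ on the two branches so that $Q$ is given by $\operatorname{Im}x>0$ and $\operatorname{Im}y>0$. The smoothing $xy=t$ remains divided exactly when $t<0$. So $\mathcal M$ is an orbifold with corners. Its interior is a moduli space of bordered Riemann surfaces, namely the halves of the smooth curves. Its corners are obtained by collapsing systems of arcs with connected complement.

Let $\mathcal T$ be the corresponding Teichmüller space with corners. Its boundary faces are indexed by the vertices of a complex $\mathsf B$ as in Lemma 4.2. To obtain $(\Sigma,U)$ from the half:

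- collapse each real circle without marked points to an interior point of $U$;
- put one point of $U$ in each interval between real marked points;
- replace each non-real marked point by a boundary circle disjoint from $U$.

The number $2\gamma+r-1$ is then the genus $b$ of the double.

A collection of faces meets exactly when it spans a simplex of $\mathsf B$. The intersection is contractible, since its interior is the Teichmüller space of the cut surface. By the nerve theorem, $\partial\mathcal T\simeq\mathsf B$. (Compare Costello's use of the nodal boundary in [C].) Lemma 4.2 and (8) give the required vanishing.

Steps 1 and 2 together prove the proposition. ∎

## 5. Proof of Theorem A

Let $\mathsf M_{h,\ell}$ be the moduli space of smooth complex curves with $\ell$ marked points, some of them framed. Unless stated otherwise, the first two are framed. By [Har, L, MW], in any fixed range of degrees and for large $h$,
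$$H^*(\mathsf M_{h,\ell})=\mathbb K[\kappa_1,\kappa_2,\dots][\psi_j:\ j\text{ unframed}].\tag{9}$$

If $x^+$ and $y^+$ are framed, we can glue them and smooth the new pair of nodes with a small parameter. Call this *sewing*. It is homotopic to gluing, so (R2) computes pullbacks under it. It preserves all other nodes and is transverse to the loci where they persist.

Let $\Theta$ be a real extension. We view its values as cohomology classes and construct $D$ by induction on cohomological degree.

**Degree 0.** Let $e$ be one of the $e_i$. Consider the degree 0 part of $\Theta_{g,\ell+1}(e,a_2,\dots,a_\ell,e)$ on the fibre over a smooth connected curve in $\overline{\mathcal R}_{g,\ell}$. This fibre is connected.

Where $z_{\ell+1}^+$ collides with $z_1^-$, the class vanishes by (R1)–(R3), because $e\cdot\iota e=0$. Where it collides with $z_1^+$, the class equals the degree 0 part of $\Theta_{g,\ell}(e,a_2,\dots,a_\ell)$. So $\Theta$ vanishes in degree 0 on connected curves. The same holds for each $\Theta^D$.

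**Inductive step.** Suppose $\Theta=\Theta^D$ in degrees below $d$, where $d\geq1$. Let $\Delta$ be the degree $d$ part of $\Theta-\Theta^D$. It satisfies (R1) and vanishes on doublets. By (R2), its pullback under a gluing map is:

- $\Delta$, for a self-gluing;
- $\Delta\times\Omega^0$, for a connected curve glued to a doublet;
- zero, for two connected curves.

In the first two cases $\eta^{-1}$ is inserted at the node.

We show that $\Delta=0$, after changing the coefficient $D_{(d-1)/2}$ if $d$ is odd. Choose one idempotent from each pair $\{e_i,\iota e_i\}$. By (R1), it suffices to treat classes whose first insertion is a chosen idempotent $e$. Put $\theta=\eta(e,e)$ and
$$\alpha=\Delta_{g,\ell}(e,e,a_3,\dots,a_\ell).$$

**Step 1: support and residues.** Let $g$ be large. Sewing a fixed three-pointed sphere at $z_1$ gives a map $\mathcal X'\to\mathcal X\setminus\mathcal X^-$ that is a homotopy section of $p$. By Proposition 4.1, it induces an isomorphism on $H^d$. It pulls $\Delta(e,\iota e,a_3,\dots)$ back to $\Delta(e\cdot\iota e,a_3,\dots)=0$. Exchanging $z_2^\pm$, we obtain
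$$\alpha|_{\mathcal X\setminus\mathcal X^+}=0.\tag{10}$$

Proposition 4.1 also shows that $H^j(\mathcal U)\to H^j(\mathcal U\setminus\mathcal U^+)$ is onto for $j\le d$. Hence
$$H^j(\mathcal U,\mathcal U\setminus\mathcal U^+)\to H^j(\mathcal U)\quad\text{is injective for }j\le d.\tag{11}$$
By the Gysin sequence, Proposition 4.1 and hence (11) remain true when further marked points are framed.

Thus $\alpha|_{\mathcal U}$ is the pushforward of a unique class on $\mathcal U^+$. We call this class its *residue*.

A curve in $\mathcal U^+$ is a smooth curve $P$ of genus $h$ joined to $\bar P$ at $k\ge1$ E-nodes, where $g=2h+k-1$. The component on which all $z_i^+$ lie in $P$ is $\mathsf M_{h,\ell+k}/S_k$, and it has codimension $k$. Write
$$\beta_{h,k}(a_3,\dots,a_\ell)\in H^{d-k}(\mathsf M_{h,\ell+k})$$
for the residue there. The residues on the other components follow from (R1). Only $k\le d$ matters.

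**Step 2: the form of the residues.** Fix a large $h_1$. Use (9) to write the two-point residue $\beta_{h_1,k}$ as a polynomial, and set all $\kappa$-classes to zero. This gives a polynomial $f_k$ in the $\psi$-classes at the $k$ E-nodes.

For large $h_2$, consider the sewing map
$$\mathcal U_{2h_1+k-1,2}\times\mathsf M_{h_2,\ell}\to\mathcal U_{g,\ell}.$$
The first factor carries the sewing point and $z_2$. The second carries the sewing point and $z_1,z_3,\dots,z_\ell$. The preimage of $\mathcal U^+$ is $\mathcal U^+\times\mathsf M_{h_2,\ell}$, and $\alpha$ pulls back to
$$\Delta(e,e)\cdot\theta^{-1}\Omega^0_{h_2,\ell}(e,e,a_3,\dots,a_\ell).$$

By transversality and (11), the same identity holds for the residues. Under sewing, each $\kappa_j$ pulls back to $\kappa_j'+\kappa_j''$, and the $\psi$-classes are preserved. Setting $\kappa'=0$ gives
$$\beta_{h_1+h_2,k}(a_3,\dots,a_\ell)=\pm\theta^{-1}\Omega^0_{h_2,\ell}(e,e,a_3,\dots,a_\ell)\,f_k.\tag{12}$$
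The sign will not matter.

**Step 3: $f_k=0$ for $k\ge2$.** For large $h$, sew a curve in $\mathcal U_{2h,3}$ to a curve in $\mathcal U_{2h+k-2,2}$. The first has framed points $(z_1,z_2,x)$ and the second has framed points $(y,z_3)$. Both curves are connected, so $\Delta(e,e,e)$ pulls back to zero.

By (12), the residue of $\Delta(e,e,e)$ is supported where $z_1^+,z_2^+,z_3^+$ all lie on $P$. The preimage of this locus is
$$\big(\mathcal U^+\cap\{x^+\in P\}\big)\times\mathcal U^+\ \sqcup\ \big(\mathcal U^+\cap\{x^-\in P\}\big)\times\mathcal U^-.$$
By (11), the pushforwards from the two displayed parts of the first factor have linearly independent images. By the Künneth formula and (11) for both factors, the pulled-back residue therefore vanishes on the first product.

Take the component of that product with one E-node on the first curve and $k-1$ on the second. There the pulled-back residue is a nonzero multiple of $f_k$. By (9), $f_k=0$.

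**Step 4: removing $f_1$.** If $d$ is even, then $f_1=0$ because it has odd degree.

If $d=2r+1$, then $f_1$ is a multiple of $\psi^r$. Add $\lambda(1+\sigma)(ez^r)$ to $D$. This does not change $\Theta^D$ in degrees below $d$. In degree $d$, it changes only the terms whose graph consists of two conjugate vertices joined by a single E-node. So it changes $f_1$ by $\pm\lambda\theta^{1-h_1}\psi^r$, and it does not affect the residues for the other chosen idempotents.

We may therefore assume $f_1=0$ for every chosen $e$. Steps 1–3 apply to the new difference $\Delta$. By (12), for every $\ell\ge2$,
$$\Delta_{g,\ell}(e,e,a_3,\dots,a_\ell)|_{\mathcal U}=0\quad\text{for all large }g.\tag{13}$$

**Step 5: adding non-real nodes.** Assume that $\Delta_{g',\ell'}=0$ whenever $2(g'-1+\ell')\le K$. We claim that $\alpha$ vanishes on $\mathcal W=\mathcal W_{g,\ell}(K)$ for large $g$.

Let $m$ count the conjugate pairs of nodes on $P\cup cP$. By (10), $\alpha$ vanishes on $\mathcal W\setminus\mathcal W^+$. Add the level sets of $(\rho,m)$ in $\mathcal W^+$ one at a time, in increasing lexicographic order. Each stage is an open set.

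Suppose $\alpha$ vanishes on a stage $O$, and let $\mathcal S$ be the next level set. It is a closed suborbifold of $O\cup\mathcal S$, so $\alpha|_{O\cup\mathcal S}$ is the pushforward of a class $\zeta$ on $\mathcal S$. We show that $\zeta=0$. Only components of codimension at most $d$ matter.

Cutting at the $m$ pairs of nodes gives gluing maps
$$\xi:\mathcal U'\times Y\to O\cup\mathcal S.$$
Here $Y$ is a product of spaces $\overline{\mathcal N}$ parametrizing the remainder. The space $\mathcal U'$ is either a space $\mathcal U_{g',\ell'}$ or the analogous space of smooth doublets, with $g'$ large and $\ell'\le\ell+d$. We have $\xi^{-1}(\mathcal S)=\mathcal U'^+\times Y$, and these preimages are finite covers of the components of $\mathcal S$.

By the gluing rules, $\xi^*\alpha$ is a sum of terms, each having $\Delta$ on one factor. A term with $\Delta$ on a factor of $Y$ vanishes because $\rho\le K$. A term with $\Delta$ on $\mathcal U'$ vanishes by (13), or because $\Delta$ vanishes on doublets. So $\xi^*\alpha=0$.

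Let $\mathsf e$ be the Euler class of the normal bundle of $\xi$. By the excess intersection formula, $\xi^*\alpha$ is the pushforward of $\mathsf e\cdot\zeta$ from $\mathcal U'^+\times Y$. That pushforward is injective, by (11) for connected curves and trivially for doublets. Thus $\mathsf e\cdot\zeta=0$.

The class $\mathsf e$ is a product of factors $\pm\psi_x\pm\psi_y$, where $x$ is an unframed point of the cut curve $P$ and $y\neq x$. By (9), $\psi_x$ is a free polynomial generator in the relevant degrees. So multiplication by $\mathsf e$ is injective there, and $\zeta=0$. This proves the claim.

**Step 6: lowering the genus.** We prove $\Delta_{g,\ell}=0$ by induction on $g-1+\ell$. The inductive hypothesis allows us to apply Step 5 with $K=2(g-1+\ell)-1$.

For large $G$, glue the first marked pair of a curve in $\overline{\mathcal R}_{g,\ell}$ to the third pair of a doublet in $\mathsf M_{G,3}$. Smoothing the new nodes maps the normal circle bundle over $\overline{\mathcal R}_{g,\ell}\times\mathsf M_{G,3}$ into $\mathcal W_{g+2G,\ell+1}(K)$. Indeed, the component that carried $z_1^+$ is absorbed into $P$, so $\rho\le K$.

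The class $\Delta(e,e,a_2,\dots,a_\ell)$ pulls back to $\theta^{-G}\Delta_{g,\ell}(e,a_2,\dots,a_\ell)$. By Step 5, this vanishes on the circle bundle. By the Gysin sequence, it is divisible on the base by $\psi_1+\psi_3'$, where $\psi_3'$ comes from $\mathsf M_{G,3}$. But it does not involve the free generator $\psi_3'$. Hence it is zero.

This completes the induction on $d$. Each coefficient of $D$ is changed at most once, so the process converges to a series with $\Theta=\Theta^D$. Together with §3, this proves Theorem A. ∎

## 6. Proofs of Theorems B and C

### 6.1. The real classes form a real extension

Property (O1) gives (R1), and (O4) gives (R3). Applying (O1) and (O4) to both halves of a doublet gives (1). The factor $\mathrm i^{(n-1)/2}$ in even genus cancels the sign in (O3), so (O2) gives (R2).

The shift (4) preserves these properties. For (R3), each new point $z^+$ can lie on either half of the doublet, and this cancels its factor $1/2$. For (R2), the preimage of a non-real node under stabilization is a chain of non-real nodes, exactly as in the complex case. By Theorem A, $\Theta=\Theta^D$ for a unique $D$.

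### 6.2. Quantization

We use Givental's formalism [Gi]. The space $\mathcal H=V((z^{-1}))$ has the symplectic form $\varpi(f,g)=\operatorname{Res}\eta(f(-z),g(z))\,dz$, and $\mathbf q=\mathbf t-z\mathbf 1$ is the coordinate on $V[z]$. Put
$$A_0=z\partial_z+\tfrac12+\mu+c_1(X)/z,\qquad A_m=A_0(zA_0)^m.$$
Apart from the constant in $L_0$, the operator $-L_m$ is the quantization of $\frac12\varpi(A_mf,f)$.

The involution $\sigma$ preserves $\varpi$ and the polarization. It commutes with $A_0$ and anticommutes with $z$. So $A_m$ preserves $\mathcal H^\sigma$ for even $m$.

**From now on, $m$ is even, and hats denote quantization on $\mathcal H^\sigma$ with $\hbar=2\epsilon^2$.** Thus $L_m^\phi=-\hat A_m$ for $m>0$.

Define $S=1+S_1/z+\cdots$ by $\eta(S_{k+1}a,b)=\langle\!\langle a\psi^k,b\rangle\!\rangle^{\mathbb C}_0$, the complex correlator at $\tau$. Conjugation of genus 0 maps shows that $S$ commutes with $\sigma$. The homogeneity identities of [Gi] and [T, §8] are
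$$SA_0S^{-1}=B_0:=z\partial_z+\tfrac12+\mu+\frac{E*}z,\qquad R^{-1}B_0R=z\partial_z+\tfrac12+\frac{E*}z.\tag{14}$$
The second is (5). Put $B_m=B_0(zB_0)^m=SA_mS^{-1}$.

Givental's operators act by
$$\hat R\mathcal F(\mathbf q)=\big(e^{\frac\hbar2\mathsf V^\sigma(\partial,\partial)}\mathcal F\big)(R^{-1}\mathbf q),\qquad\hat S^{-1}\mathcal F(\mathbf q)=e^{W(\mathbf q,\mathbf q)/2\hbar}\mathcal F([S\mathbf q]_+).$$
Here $\mathsf V^\sigma=\frac12(\mathsf V+(1\otimes\sigma)\mathsf V)$, and $W$ is the complex genus 0 two-point form at $\tau$. Conjugation by these operators commutes with quantization up to additive constants. This follows from the commutation relations of quadratic Hamiltonians, so it holds on $\mathcal H^\sigma$ as it does on $\mathcal H$.

For a $\sigma$-invariant doubly infinite series $f=f_++f_-$, split into nonnegative and negative powers of $z$, put
$$\hat f=\epsilon\,\partial_{f_+}-\frac1{2\epsilon}\varpi(f_-,\mathbf q).$$
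Then $[\hat B_m,\hat f]=\widehat{B_mf}$.

We write $\doteq$ for equality up to a factor independent of $\mathbf t$. An operator $\mathsf P$ *is scalar on* $\mathcal F$ if $\mathcal F^{-1}\mathsf P\mathcal F$ is independent of $\mathbf t$.

### 6.3. The real Givental formula

Define the ancestor potential
$$\mathcal A^D=\exp\sum_{g,\ell}\frac{\epsilon^{g-1}}{2^\ell\ell!}\int\Theta^D_{g,\ell}(\mathbf t,\dots,\mathbf t),\qquad\mathbf t\in V[z]^\sigma.$$
For each $(g,\ell)$ only finitely many variables occur. So $\partial_{f_+}$ and the translation $e^{\hat D}$ are well defined on these potentials.

In (2), average over the choices of one vertex from each conjugate pair. The result is a sum over ordinary connected graphs, with the following weights:

- each vertex contributes $\frac12\epsilon^{2h-2}\Lambda$;
- each edge contributes $\epsilon^2(\mathsf V+(1\otimes\sigma)\mathsf V)=\hbar\mathsf V^\sigma$;
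- each leg contributes $R^{-1}\mathbf t$ or $\epsilon R^{-1}D$.

By Wick's formula,
$$\mathcal A^D\doteq e^{\hat D}\hat R\,\mathcal K.\tag{15}$$
Here $\mathcal K$ is a product of Witten–Kontsevich partition functions, one for each pair $\{e_i,\iota e_i\}$, with genus parameter $\epsilon^2/\theta_i$.

Next we compare descendants with ancestors, following [KM]. Let $(g,\ell)$ be stable, and let $\bar\psi_1$ be the class pulled back from $\overline{\mathcal R}_{g,\ell}$. The difference $\psi_1-\bar\psi_1$ is represented by the locus where $z_1^+$ lies on a rational tail carrying no other point of the first $\ell$ pairs.

Such a tail is disjoint from its conjugate, since otherwise $(g,\ell)=(0,1)$. So it is attached at a non-real node, and the splitting rule applies. Each extra $\tau$-point can lie on the tail as $z^+$ or as $z^-$, which cancels its factor $1/2$. For the real correlators shifted as in (4), this gives
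$$\langle\!\langle a\psi^{k+1}\bar\psi^j,\dots\rangle\!\rangle=\langle\!\langle a\psi^k\bar\psi^{j+1},\dots\rangle\!\rangle+\langle\!\langle(S_{k+1}a)\bar\psi^j,\dots\rangle\!\rangle.$$
Thus a descendant insertion $a(z)$ equals the ancestor insertion $[Sa]_+$.

Expand $Z$ at $\mathbf t=\tau$. The complex terms obey the usual ancestor–descendant formula. The only nonconstant real term not yet accounted for has $(g,\ell)=(0,1)$, and it is linear. Hence there is a series $D^-\in(z^{-1}V[[z^{-1}]])^\sigma$ with
$$Z\doteq\hat S^{-1}e^{\widehat{D^-}}\mathcal A^D\doteq\hat S^{-1}e^{\widehat{D^-}}e^{\hat D}\hat R\,\mathcal K.\tag{16}$$

### 6.4. The constraint $L_0^\phi$

For $a_i\in H^{2p_i}(X)$, a nonzero real invariant $\langle a_1\psi^{k_1},\dots,a_\ell\psi^{k_\ell}\rangle^\phi_{g,B}$ satisfies
$$\sum(k_i+p_i)=\tfrac12\big((1-g)(n-3)+c_1(B)\big)+\ell.$$
The real dilaton equation has the factor $2(g-1+\ell)$. The divisor equation for $c_1$ has the factor $c_1(B)$ and twice the usual descendant corrections. The normalization $2^{-\ell}$ halves all of these.

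The vector-field part of $L_0^\phi$ therefore multiplies this term of $F_g^{\mathbb R}$ by
$$\sum\Big(k_i+p_i+\frac{1-n}2\Big)-\frac{3-n}2(g-1+\ell)-\frac12c_1(B)=0.$$

The dilaton and divisor equations could have exceptional terms in degree $B=0$, from $(g,\ell)=(0,2)$ and $(1,1)$. Both vanish. In the first case the moduli space is $S^1\times X^\phi$, the $\psi$-classes vanish, and all other insertions come from $X^\phi$. In the second case the obstruction bundle has odd rank $n$, so its rational Euler class is zero.

Thus the vector field kills every $F_g^{\mathbb R}$. Together with the complex $L_0$ equation, this gives $L_0^\phi Z=0$.

### 6.5. Proof of Theorem C

Let $u_i$ be the eigenvalue of $E*$ on $e_i$. By (14), the operator $R^{-1}B_mR$ acts on the $e_i$-summand as
$$z^{-1}\big(z^2\partial_z+z/2+u_i\big)^{m+1}.$$
This is a linear combination of the operators $z^{-1}(z^2\partial_z+z/2)^{j+1}$ with $j\geq-1$, which define the Virasoro constraints of a point. By the Witten–Kontsevich theorem [K], its quantization is scalar on $\mathcal K$. By (15),
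$$\hat B_m-\widehat{B_mD}\quad\text{is scalar on }\mathcal A^D.$$

On the other hand, (16) shows that $\hat A_m$ is scalar on $Z$ if and only if $\hat B_m+\widehat{B_mD^-}$ is scalar on $\mathcal A^D$. The constants produced by these two conjugations are finite sums, because $\hat B_m$ has only finitely many second-order terms and multiplication terms.

Put $\Phi=D+D^-$. Subtracting, we find
$$\hat A_m\text{ is scalar on }Z\iff\widehat{B_m\Phi}\text{ is scalar on }\mathcal A^D.\tag{17}$$

By §6.4, $\hat f$ is scalar on $\mathcal A^D$ for $f=B_0\Phi$. Let $\bar F_0$ be the complex genus 0 ancestor potential. The coefficient of $\epsilon^{-1}$ shows that $\partial_{f_+}\bar F_0-\varpi(f_-,\mathbf q)$ is constant on $V[z]^\sigma$. The first term is at least quadratic in $\mathbf t$, so $f_-=0$. Lemma 3.1 then gives $f_+=0$. Thus
$$B_0\Phi=0.\tag{18}$$

Since $B_m=(B_0z)^mB_0$, we also have $B_m\Phi=0$. By (17), every $\hat A_m$ is scalar on $Z$.

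It remains to show that the scalar is zero for $m>0$. We have $[A_0,A_m]=mA_m$. The quantization cocycle of this pair is a multiple of the trace of the composite of components
$$V_-\xrightarrow{A_0}z^{-1}V_+\xrightarrow{A_m}V_-.$$
This map raises cohomological degree by $2m$, so its trace is zero. Hence $m\hat A_mZ=[\hat A_0,\hat A_m]Z=0$. ∎

### 6.6. Proof of Theorem B

The first equation in (6) is (3) for $\ell=2$. It determines $D_0\in V_-$, because products of two elements of $V_-$ span $V_+$. The recursion in (6) is the coefficient of $z^k$ in (18).

The recursion determines $D$ because $E*$ is invertible. Indeed, the $u_i$ are canonical coordinates, so for $a\in V_-$ the derivative $\partial_au_i$ is the eigenvalue of $a*$ on $e_i$. Taking $a=e_i-\iota e_i$ shows that $u_i\neq0$ in $\mathbb K$.

Equations (2), (5) and (6) now determine all real ancestors. By §6.3, they determine all descendants with $\ell\ge1$ and $(g,\ell)\neq(0,1)$. The remaining invariants follow from the divisor equation for $[\omega]$ and the dilaton equation. ∎

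## 7. Consequences and examples

*Proof of Corollary D.* Here $L=\mathcal O(N)$, which gives the stated quantum relation, and $E=2NH$ is invertible. For odd $b\le2N-1$, the dimension constraint and the divisor equation give
$$\int\Theta_{0,2}(H,H^b)=\mathrm i^{N-1}s\,q\,\delta_{b,2N-1}.$$
So $D_0=\frac12\mathrm i^{N-1}sq\,H^{-1}$. The operator $k+\frac12+\mu$ acts on $H^{-k-1}$ by $2N(\lfloor k/2N\rfloor+\frac12)$. The formula now follows from (6). ∎

As a check, take $\mathbb P^3$ and three point insertions in (3). The $D_0$ term vanishes because no conic passes through four general points. The $D_1$ term gives
$$\langle\mathrm{pt},\mathrm{pt},\mathrm{pt}\rangle^\phi_{\deg3}=-\langle\mathrm{pt}\rangle^\phi_{\deg1}$$
for the unweighted invariants, in agreement with [GZ1].

*Proof of Corollary E.* Two graphs contribute on $\overline{\mathcal R}_{1,1}$. Each has two conjugate rational vertices, joined either by two E-nodes or by a conjugate pair of nodes. Since $\mathsf V(0,0)=(1\otimes R_1)\eta^{-1}$, formula (2) gives
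$$\int_{\overline{\mathcal R}_{1,1}}\Theta_{1,1}(E)=\tfrac12\eta(E,D_0*D_0)-\tfrac12\operatorname{tr}\big((E*)\,\iota R_1\big).$$

The left side vanishes by the genus 1 dimension constraint, the divisor equation, and the degree 0 vanishing in §6.4. Also $\mu=[R_1,E*]$, and $\iota$ anticommutes with $E*$. Hence $\operatorname{tr}(\iota\mu)=2\operatorname{tr}((E*)\iota R_1)$, which proves (7).

If the trace is nonzero, then $D_0\ne0$, so some primary real genus 0 invariant is nonzero by (6). Those of degree 0 vanish, since their integrands on $\overline{\mathcal R}_{0,\ell}\times X^\phi$ come from $X^\phi$. ∎

For $\mathbb P^{2N-1}$, the two sides of (7) are $-Ns^2/2$ and $-N/2$. So (7) recovers $s=\pm1$, which also checks the signs in (O3) and (O4) against each other.

**Examples.** Suppose that $H^{\rm odd}(X;\mathbb Q)=0$, that $\phi^*=-1$ on $H^2$, and that the small quantum cohomology is generically semisimple. Then $B-\phi_*B=2B$, so our specialization of the Novikov variables is injective, and $X$ is real semisimple. This covers:

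- the spaces $\mathbb P^{2N-1}$;
- products of an odd number of them;
- the Grassmannians $\mathrm{Gr}(k,2N)$ with $k$ odd and the quaternionic involution.

Now let $n=2N-1\ge3$, and blow up $\mathbb P^n$ at any number of conjugate pairs of points, with exceptional divisors $E_j$. The real locus is unchanged, and $L=\mathcal O(NH-(N-1)\sum E_j)$ gives a real orientation.

Let $y_j^{1-n}$ be the Novikov variable of a line in $E_j$. Apply Bayer's lemma [B, §3.4] at each point. In the basis $H^a,(y_jE_j)^b$, the small quantum product has no negative powers of any $y_j$. At $y=0$ it is the product of $QH^*(\mathbb P^n)$ with semisimple algebras.

By the dimension constraint, the discriminant is polynomial in $y$ in each degree, and it is nonzero at $y=0$. It therefore remains nonzero when the variables of conjugate points are identified up to roots of unity. So these blow-ups are real semisimple, and Theorems B and C apply to them.
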